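\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SL}{SL}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\pair}[2]{\langle #1, #2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newtheorem{fact}{Fact}
\newtheorem*{corollary}{Corollary}

\title{Families of abelian varieties with many moduli\\ and arithmetic monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
  We study the monodromy group of a family of $g$-dimensional
  principally polarized abelian varieties whose very general member is
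  simple. We prove that it has finite index in $\Sp_{2g}(\ZZ)$ if the
  family has at least $g(g+3)/4$ moduli, and that $g$ moduli suffice if
  the group contains a transvection.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $S$ be a connected nonsingular quasi-projective variety over $\CC$,
let $\mathcal X \to S$ be a family of principally polarized abelian
varieties of dimension $g \ge 2$ and let
\begin{equation*}
  \mu\colon S \to A_g
\end{equation*}
be its moduli map. The dimension $m$ of the image of $\mu$ is the
\emph{number of moduli} of the family. It is at most
$\dim A_g = g(g+1)/2$. The action of $\pi_1(S)$ on the first homology of
a fiber defines the \emph{monodromy group}
\begin{equation*}
  \Gamma \subset \Sp_{2g}(\ZZ).
\end{equation*}

\begin{question}[Griffiths--Schmid \cite{GrSc75}]
  Does $\Gamma$ have finite index in the group of integral points of its
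  Zariski closure?
\end{question}
Examples of Deligne--Mostow \cite{DeMo86} and Nori \cite{No86} show that
the index can be infinite, in which case $\Gamma$ is called \emph{thin}.
In these examples the Zariski closure is a proper subgroup of the
symplectic group. This leaves the following question (see \cite{Sa14}
for a survey of thin monodromy).
\begin{question}
  \label{q:dense}
  Suppose that $\Gamma$ is Zariski dense in $\Sp_{2g}$. Does it have
  finite index in $\Sp_{2g}(\ZZ)$?
\end{question}
For variations of Hodge structure of weight three, the analogous question
has a negative answer \cite{BrTh14}. Positive answers are known for many
particular families, where one can work with explicit generators or with
a lattice of vanishing cycles \cite{AC79, Be86, Ja83, SiVe14}.

Much less is known if we only assume that the family is large. The
closest earlier result is due to Hain \cite{Ha12}. He proved that if
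$g \ge 3$ and $S$ dominates a divisor in $A_g$ or in the moduli space of
curves, then the \emph{closure} of $\Gamma$ has finite index in
$\Sp_{2g}(\widehat\ZZ)$. Divisors in moduli spaces of curves in positive
characteristic have recently been treated by Luo and Watanabe
\cite{LuWa26}. A thin group can be dense in $\Sp_{2g}(\widehat\ZZ)$, so
such results do not decide Question~\ref{q:dense} even for divisors in
$A_g$.

\smallskip

We will prove that a large number of moduli rules out thin monodromy.
Recall that a \emph{transvection} is a symplectic transformation $\gamma$
such that $\gamma - 1$ has rank one.
\begin{theorem}
  \label{thm:main}
  Assume that the very general fiber of $\mathcal X \to S$ is simple and
  that one of the following conditions holds.
  \begin{itemize}
  \item[(i)] $m \ge g$ and $\Gamma$ contains a transvection.
  \item[(ii)] $m \ge g(g+3)/4$.
  \end{itemize}
  Then $\Gamma$ has finite index in $\Sp_{2g}(\ZZ)$.
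\end{theorem}
Zariski density of $\Gamma$ implies that the very general fiber is
simple. Hence Question~\ref{q:dense} has a positive answer under either
condition. We do not settle it for arbitrary families, and in particular
not for those with fewer than $g$ moduli.

The bound in (ii) is optimal up to its linear term. For even $g$, abelian
varieties with multiplication by a real quadratic field form families
with $g(g+2)/4$ moduli, with simple very general fiber and with monodromy
of infinite index. Hilbert modular varieties of dimension $g$ show in the
same way that the transvection cannot be omitted from (i).

\begin{corollary}
  The monodromy group has finite index in $\Sp_{2g}(\ZZ)$ for
  \begin{itemize}
  \item[(a)] every family dominating a subvariety of $A_g$ of codimension
    at most $g - 2$,
  \item[(b)] every family of nonsingular curves of genus $g$ which has at
    least $g$ moduli, has a simple very general Jacobian, and has an
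    irreducible curve with one node among its stable limits.
  \end{itemize}
\end{corollary}
For (a), note that the non-simple abelian varieties form a countable
union of subvarieties of codimension at least $g-1$, and that
$g(g+1)/2 - (g-2) \ge g(g+3)/4$. The locus $A_1 \times A_{g-1}$ shows
that the codimension is sharp. Part (b) follows from (i) by the Torelli
theorem and the Picard--Lefschetz formula.

\smallskip

The proof is organized as follows. A Zariski dense subgroup of
$\Sp_{2g}(\ZZ)$ has finite index once it contains transvections along
three lines of one isotropic plane. This is a version of criteria of
Venkataramana \cite{Ve87} and Singh--Venkataramana \cite{SiVe14}, and we
include a proof in Section~\ref{sec:trans}. In Section~\ref{sec:red} we
reduce to families whose very general fiber has the largest possible
Mumford--Tate group.

In Section~\ref{sec:split} we find many subvarieties of $S$ along which
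the abelian varieties split off a factor that varies freely in moduli.
Intersections with loci of products have been studied since
\cite{CoPi90}. Their construction by means of the Ax--Schanuel theorem is
an idea we take from Grushevsky, Mondello, Salvati Manni and Tsimerman
\cite{GMST24}, who used it to bound the dimension of compact subvarieties
of $A_g$; see also \cite{EtSc22, KhUr23}. Our additional observation is
that the homology of the factor can be made to contain a
\emph{prescribed} isotropic subspace.

We take this subspace to be the image of $\gamma - 1$ for a unipotent
element $\gamma \in \Gamma$. The monodromy of the subvariety then
conjugates $\gamma$ by an entire arithmetic group, whatever it does on
the complementary factor. For a transvection $\gamma$, three such
subvarieties produce the three lines we need
(Section~\ref{sec:one}). In higher rank, one subvariety and the normal
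subgroup theorem of Margulis suffice, and under condition (ii) a suitable
$\gamma$ always exists (Section~\ref{sec:higher}).

\subsection*{Notations and Conventions}

We write $V = \QQ^{2g}$ for the first homology of a fiber and
$\pair{\cdot}{\cdot}$ for its symplectic form. Subspaces of $V$ are
rational, while subspaces of $V_\RR$ need not be. For $a, b \in V$ we
define $N_{a,b} \in \fsp(V)$ by
\begin{equation*}
  N_{a,b}(x) = \pair xa b + \pair xb a.
\end{equation*}
The transvections along the line $\QQ v$ are the elements $1 + tN_{v,v}$
with $t \in \QQ^\times$. If $P$ is a rational symplectic space, a subgroup
of $\Sp(P)$ is \emph{arithmetic} if it is commensurable with the
stabilizer of a lattice.

Let $\HH(P)$ be the Siegel space of positive compatible complex
structures on $P_\RR$. We put $\HH = \HH(V)$ and
$A_g(3) = \Gamma(3) \backslash \HH$, where $\Gamma(3)$ is the principal
congruence subgroup of level three. We also use the numbers
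\begin{equation*}
  a_k = \frac{k(k+1)}2, \qquad
  d_h = a_g - a_{g-h} = a_h + h(g-h).
\end{equation*}
In particular, $d_1 = g$.

\begin{fact}
  \label{fact:dom}
  If $Y \to M$ is a dominant morphism of irreducible varieties and $M$ is
  nonsingular, the image of $\pi_1(Y)$ has finite index in $\pi_1(M)$.
\end{fact}
\begin{proof}
  Apply \cite[Proposition~2.10]{Ko95} to the nonsingular locus of $Y$.
\end{proof}
Hence a dominant base change replaces $\Gamma$ by a subgroup of finite
index. All our hypotheses and conclusions are unaffected by such a
change. After adding a level structure and passing to the image of the
moduli map, we may therefore assume that
\begin{equation*}
  S \subset A_g(3)
\end{equation*}
is a connected nonsingular locally closed subvariety of dimension $m$. We
fix a connected component $\tilde S$ of its preimage in $\HH$. Then
$\Gamma$ is the stabilizer of $\tilde S$ in $\Gamma(3)$.

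\section{Transvections}
\label{sec:trans}

We begin with the criterion for finite index. The root vectors of
$\fsp(V)$ with respect to a symplectic basis are the $N_{a,b}$ for which
$a$ and $b$ are orthogonal, possibly equal, basis vectors.
\begin{fact}
  \label{fact:tits}
  Let $g \ge 2$ and let $t$ be a positive integer. The elements
  $\exp(tN)$, where $N$ runs through the root vectors for a symplectic
  basis of $V$, generate an arithmetic subgroup of $\Sp(V)$.
\end{fact}
\begin{proof}
  This is the symplectic case of a theorem of Tits \cite{Ti76}.
\end{proof}

\begin{lemma}
  \label{lem:crit}
  Suppose that $\Gamma$ is Zariski dense in $\Sp(V)$ and contains
  transvections along three distinct lines of an isotropic plane
  $\Pi \subset V$. Then $\Gamma$ has finite index in $\Sp_{2g}(\ZZ)$.
\end{lemma}
\begin{proof}
  Let $\mathcal N$ be the set of nilpotent $N \in \fsp(V)$ such that
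  $\exp(tN) \in \Gamma$ for all sufficiently divisible integers $t$. It is
  stable under rational scalars, under sums of commuting elements and
  under conjugation by $\Gamma$. The $N_{a,b}$ with $a, b \in \Pi$ commute
  and span a space of dimension three, for which the logarithms of the
  three given transvections are a basis. So all of them lie in
  $\mathcal N$. By conjugation, $\Gamma$ contains a transvection along
  every line of $\gamma\Pi$ for every $\gamma \in \Gamma$.

  Choose a basis $v, w$ of $\Pi$ and put
  \begin{equation*}
    E = \{a \in v^\perp : N_{v,a} \in \mathcal N\} \supset \Pi.
  \end{equation*}
  For $a, b \in v^\perp$, the bracket
  $[N_{v,a}, N_{v,b}] = \pair ba N_{v,v}$ commutes with $N_{v,a}$ and
  $N_{v,b}$. Hence
  \begin{equation*}
    \exp(tN_{v,a}) \exp(tN_{v,b})
    = \exp(tN_{v,a+b}) \exp\left(\tfrac12 t^2 \pair ba N_{v,v}\right).
  \end{equation*}
  As $N_{v,v} \in \mathcal N$, this shows that $E$ is a subspace.

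  We claim that $E = v^\perp$. For $\gamma \in \Sp(V)$ consider the vector
  \begin{equation*}
    u_\gamma = \pair{\gamma w}{v}\, \gamma v - \pair{\gamma v}{v}\, \gamma w
    \ \in\ \gamma\Pi \cap v^\perp.
  \end{equation*}
  If $\gamma \in \Gamma$ and $\pair{u_\gamma}{w} \ne 0$, a transvection in
  $\Gamma$ along $u_\gamma$ fixes $v$ and sends $w$ to $w + cu_\gamma$ with
  $c \ne 0$. Conjugating $N_{v,w}$ by it, we find that $u_\gamma \in E$.

  Suppose that $E \ne v^\perp$, and choose $y \in E^\perp$ outside
  $\QQ v$. The regular function
  \begin{equation*}
    \gamma \mapsto \pair{u_\gamma}{w} \pair{u_\gamma}{y}
  \end{equation*}
  vanishes on $\Gamma$. Since $\Gamma$ is Zariski dense and $\Sp(V)$ is
  irreducible, $\pair{u_\gamma}{z}$ vanishes identically for $z = w$ or
  for $z = y$. Because $z \notin \QQ v$, this is the value on
  $(\gamma v, \gamma w)$ of a fixed alternating form of rank two. By
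  Witt's theorem this form vanishes on all isotropic planes, so it is a
  multiple of the symplectic form. This contradicts $g \ge 2$ and proves
  the claim.

  By Zariski density, there is a vector $v' \in \Gamma v$ with
  $\pair{v'}{v} \ne 0$. The claim and its conjugate say that $\mathcal N$
  contains $N_{v,a}$ for all $a \in v^\perp$ and $N_{v',b}$ for all
  $b \in v'^\perp$. If $a$ and $b$ are orthogonal to each other and to
  $v$ and $v'$, then
  \begin{equation*}
    [N_{v,a}, N_{v',b}] = \pair{v'}{v} N_{a,b}
  \end{equation*}
  commutes with $N_{v,a}$ and $N_{v',b}$. Taking the commutator of the
  exponentials gives $N_{a,b} \in \mathcal N$. Thus $\mathcal N$ contains
  all root vectors for a symplectic basis which includes $v$ and a
  multiple of $v'$, and Fact~\ref{fact:tits} applies.
\end{proof}

\section{Reduction to Hodge generic families}
\label{sec:red}

Let $G \subset \GSp(V)$ be the Mumford--Tate group at a very general point
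of $\tilde S$, and let $\fg$ be its Lie algebra. The group $G$ is
connected and reductive, and it contains the Mumford--Tate group at every
point of $\tilde S$. By theorems of Deligne and Andr\'e \cite{An92}, the
identity component of the Zariski closure of $\Gamma$ is a normal subgroup
of the derived group of $G$. Moreover, $\tilde S$ lies in a single orbit of
$G(\RR)$, so that
\begin{equation}
  \label{eq:orbit}
  m \le \dim \fg^{-1,1}.
\end{equation}
The very general fiber is simple if and only if $V$ is an irreducible
representation of $G$ over $\QQ$.

A point is \emph{Hodge generic} if its Mumford--Tate group is $\GSp(V)$.
We call $S$ Hodge generic if $G = \GSp(V)$. In this case $\Gamma$ is
Zariski dense in $\Sp(V)$ as soon as it is infinite.

\begin{lemma}
  \label{lem:generic}
  Under the hypotheses of Theorem~\ref{thm:main}, $S$ is Hodge generic.
\end{lemma}
\begin{proof}
  Since $G$ contains the scalars, it suffices to show that
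  $\fg \supset \fsp(V)$.

  In case (i), $\fg$ contains $N_{v,v}$ for some nonzero $v \in V$. The
  orbit $O = G(\CC)v$ is an irreducible variety. Its span is $G$-stable
  and defined over $\QQ$, hence equal to $V_\CC$. Let
  $\mathfrak l \subset \fg_\CC$ be the Lie algebra generated by the
  $N_{\delta,\delta}$ with $\delta \in O$. If $U \subset V_\CC$ is stable
  under $\mathfrak l$, every $\delta \in O$ lies in $U$ or in $U^\perp$.
  Therefore $O \subset U$ or $O \subset U^\perp$, and $U$ is $V_\CC$ or $0$.
  An irreducible Lie algebra generated by elements of the form
  $N_{\delta,\delta}$ is the full symplectic Lie algebra
  \cite[Lemme~5.11]{De74}.

  In case (ii), we assume that $G \ne \GSp(V)$ and show that
  $\dim \fg^{-1,1} \le g(g+2)/4$, which contradicts \eqref{eq:orbit}.

  Suppose first that $V_\CC$ is reducible. Its irreducible constituents
  are Galois conjugate, so they have a common dimension $n \le g$. We can
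  write $V_\CC$ as an orthogonal sum of nondegenerate $G$-stable subspaces,
  each of which is either irreducible or a sum $U \oplus U'$ of two
  irreducible subspaces in duality. On a summand of the first kind,
  $\fg^{-1,1}$ acts through a space of dimension at most
  $a_{n/2} = n(n+2)/8$. On a summand of the second kind, the action is
  determined by a linear map between the two Hodge components of $U$, so
  it is through a space of dimension at most $n^2/4$. In both cases, a
  summand of dimension $e$ contributes at most $e(n+2)/8$. The total is at
  most $g(g+2)/4$.

  Suppose now that $V_\CC$ is irreducible. It is then a tensor product of
  nontrivial representations $V_j$ of the simple factors $\fg_j$ of
  $\fg_\CC$. The Hodge grading on $V_\CC$ has only two weights, so it is
  noncentral on at most one factor, say $\fg_1$, and
  $\fg^{-1,1} \subset \fg_1$. If there is a second factor, then
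  $\dim V_1 \le g$ and $\dim \fg^{-1,1} \le g^2/4$. Otherwise we use the
  classification of Satake and Deligne \cite[Table~1.3.9]{De79}. Apart
  from the standard representation of $\fsp_{2g}$, the representations on
  their list which carry an invariant symplectic form are
  \begin{itemize}
  \item the representation $\bigwedge^j \CC^{2j}$ of $\mathfrak{sl}_{2j}$
    for odd $j \ge 3$, with $\dim \fg^{-1,1} = 2j - 1$,
  \item certain spin or half-spin representations of $\mathfrak{so}_k$ for
    $k \ge 11$, with $2g = 2^{\lfloor (k-1)/2 \rfloor}$ and
    $\dim \fg^{-1,1} = k - 2$.
  \end{itemize}
  For each of these, $\dim \fg^{-1,1} \le g \le g(g+2)/4$.
\end{proof}

Theorem~\ref{thm:main} is thus a consequence of the next statement, whose
first part extends (i) to unipotent elements of higher rank.

\begin{theorem}
  \label{thm:red}
  Let $S$ be Hodge generic. Then $\Gamma$ has finite index in
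  $\Sp_{2g}(\ZZ)$ in each of the following cases.
  \begin{itemize}
  \item[(a)] $\Gamma$ contains an element $1 + N$ with $N^2 = 0$ and $N$
    of rank $h \ge 1$, and
    \begin{equation*}
      m \ge d_h = hg - \binom h2.
    \end{equation*}
  \item[(b)] $m \ge g(g+3)/4$.
  \end{itemize}
\end{theorem}
From now on, $S$ is assumed to be Hodge generic.

\section{Splittings}
\label{sec:split}

Throughout this section we fix an isotropic subspace $W \subset V$ of
dimension $h$, where $1 \le h \le g - 1$, and we assume that $m \ge d_h$.

For a nondegenerate subspace $P \subset V_\RR$ of dimension $2h$, the
complex structures which preserve $P$ form a submanifold
\begin{equation*}
  D_P = \HH(P) \times \HH(P^\perp) \subset \HH.
\end{equation*}
We say that $P$ is \emph{free} if the image of $\tilde S \cap D_P$ in
$\HH(P)$ has nonempty interior. Our aim is to find free subspaces which
contain $W$, first over $\RR$ and then over $\QQ$.

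\subsection{over the real numbers}

We will use the following form of the Ax--Schanuel theorem.
\begin{fact}
  \label{fact:as}
  Let $L \subset \HH$ be an irreducible algebraic subvariety of codimension
  $d \le m$, and let $J \in \tilde S \cap L$ be a Hodge generic point. Then
  $\tilde S \cap L$ has dimension $m - d$ at $J$.
\end{fact}
\begin{proof}
  Let $U$ be an irreducible component of $\tilde S \cap L$ through $J$. Its
  dimension is at least $m - d$. If it is larger, then
  \cite[Theorem~1.1]{MPT19}, applied to the product of $L$ with the closure
  of $S$, says that the image of $U$ lies in a proper weakly special
  subvariety of $A_g(3)$. The adjoint group of $\GSp(V)$ is simple, so a
  proper weakly special subvariety through a Hodge generic point is a
  point. This contradicts $\dim U > 0$.
\end{proof}

\begin{proposition}
  \label{prop:real}
  In the Grassmannian of $2h$-dimensional subspaces of $V_\RR$ containing
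  $W_\RR$, there is a nonempty open subset $\mathcal U_W$ all of whose
  members are nondegenerate and free.
\end{proposition}
\begin{proof}
  Choose a Hodge generic point $J \in \tilde S$. Since $W$ is isotropic and
  the form $\pair{x}{Jx}$ is definite, we have $W_\RR \cap JW_\RR = 0$. The
  subspace
  \begin{equation*}
    P_0 = W_\RR \oplus JW_\RR
  \end{equation*}
  is stable under $J$ and therefore nondegenerate. Real symplectic bases of
  $P_0$ and $P_0^\perp$ identify $\HH$ with the space of symmetric block
  matrices
  \begin{equation*}
    \tau = \begin{pmatrix} \tau_{11} & \tau_{12} \\
      \tau_{12}^t & \tau_{22} \end{pmatrix}
  \end{equation*}
  with positive definite imaginary part. In these coordinates $D_{P_0}$ is
  defined by $\tau_{12} = 0$, and $\tau_{11}$ is its projection to
  $\HH(P_0)$. Consider the holomorphic map
  \begin{equation*}
    \rho = (\tau_{11}, \tau_{12})\colon \HH \to \CC^{d_h}.
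  \end{equation*}
  Its fiber $L$ through $J$ is an irreducible algebraic subvariety of
  codimension $d_h$. By Fact~\ref{fact:as}, $\tilde S \cap L$ has
  codimension $d_h$ in $\tilde S$ at $J$. We can therefore find a small
  holomorphically embedded closed ball $B \subset \tilde S$ of dimension
  $d_h$, centered at $J$, such that $B \cap L = \{J\}$. Choose
  $\varepsilon > 0$ with $|\rho - \rho(J)| > 2\varepsilon$ on $\partial B$.

  Every subspace $P$ sufficiently close to $P_0$ is of the form
  $\sigma P_0$, where $\sigma \in \Sp(V_\RR)$ is so close to the identity
  that $|\rho \circ \sigma^{-1} - \rho| < \varepsilon$ on $B$. By
  Rouch\'e's theorem in several variables, $\rho(\sigma^{-1}B)$ contains
  the open ball of radius $\varepsilon$ around $\rho(J)$. Since
  $\tau_{12}(J) = 0$, it contains $(\tau_{11}, 0)$ for all $\tau_{11}$ in a
  nonempty open subset of $\HH(P_0)$. As $D_P = \sigma D_{P_0}$, the
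  subspace $P$ is free.
\end{proof}

\subsection{over the rational numbers}

Rational subspaces are dense in $\mathcal U_W$. Let $P \subset V$ be one of
them. We regard $\Sp(P)$ as the subgroup of $\Sp(V)$ acting trivially on
$P^\perp$, and similarly for $\Sp(P^\perp)$. Set
\begin{equation*}
  \Delta_P = \Gamma(3) \cap \Sp(P), \qquad
  M_P = \Delta_P \backslash \HH(P).
\end{equation*}
Then $M_P$ is a nonsingular quasi-projective variety whose fundamental
group is the arithmetic group $\Delta_P$. The natural map
\begin{equation*}
  M_P \times M_{P^\perp} \to A_g(3)
\end{equation*}
is algebraic by Borel's theorem \cite{Bo72}. Let $Y_P$ be the preimage of
$S$. Finally, we define
\begin{equation*}
  \Gamma_P = \{\gamma \in \Gamma : \gamma P = P\}, \qquad
  \Lambda_P = \{\gamma|_P : \gamma \in \Gamma_P\} \subset \Sp(P).
\end{equation*}

\begin{proposition}
  \label{prop:rat}
  For every rational $P \in \mathcal U_W$, some irreducible component of
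  $Y_P$ dominates $M_P$, and $\Lambda_P$ is an arithmetic subgroup of
  $\Sp(P)$.
\end{proposition}
Here $\Lambda_P$ is only a quotient of a subgroup of $\Gamma$. We have no
control over the action of $\Gamma_P$ on $P^\perp$.
\begin{proof}
  The set $\tilde S \cap D_P$ maps to $Y_P$, and its image in $M_P$ has
  nonempty interior. The finitely many components of $Y_P$ which do not
  dominate $M_P$ have nowhere dense images. So there is a point
  $x \in \tilde S \cap D_P$ whose image $y$ lies on a dominant component $Y$.

  A loop in $Y$ based at $y$ lifts to a path in $D_P$ from $x$ to
  $\gamma x$, where
  \begin{equation*}
    \gamma = (\gamma_1, \gamma_2) \in \Delta_P \times \Delta_{P^\perp}.
  \end{equation*}
  The path lies over $S$, so it stays in $\tilde S$, and
  $\gamma \in \Gamma_P$. The element $\gamma_1$ is the class of the image of
  the loop in $\pi_1(M_P)$. By Fact~\ref{fact:dom}, $\Lambda_P$ contains a
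  subgroup of finite index of $\Delta_P$. It also preserves the lattice
  $P \cap \ZZ^{2g}$, so it is arithmetic.
\end{proof}

\section{Rank one}
\label{sec:one}

In this section we prove Theorem~\ref{thm:red}(a) for $h = 1$. So let
$m \ge g$, and suppose that $\Gamma$ contains a transvection along
$W = \QQ v$. In particular, $\Gamma$ is infinite and hence Zariski dense.

Choose $u \in V$ with $\pair vu = 1$ such that the plane spanned by $v$ and
$u$ lies in $\mathcal U_W$. Since $g \ge 2$ and $\mathcal U_W$ is open,
there is a nonzero $w \in V$, orthogonal to $v$ and $u$, such that the
three planes
\begin{equation*}
  P_j = \QQ v \oplus \QQ(u + jw), \qquad j = -1, 0, 1,
\end{equation*}
lie in $\mathcal U_W$. We use the basis $v, u + jw$ to identify $\Sp(P_j)$
with $\SL_2(\QQ)$. By Proposition~\ref{prop:rat}, each $\Lambda_{P_j}$ is
then commensurable with $\SL_2(\ZZ)$. Therefore there is a single integer
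$b \ne 0$ such that
\begin{equation*}
  \begin{pmatrix} 1 & 0 \\ b & 1 \end{pmatrix}
  \in \Lambda_{P_{-1}} \cap \Lambda_{P_0} \cap \Lambda_{P_1}.
\end{equation*}
Lifting this matrix to $\Gamma_{P_j}$, we obtain elements
$\gamma_j \in \Gamma$ with
\begin{equation*}
  \gamma_j v = (v + bu) + jbw.
\end{equation*}
These vectors span three distinct lines in the plane spanned by $v + bu$
and $w$, which is isotropic. The conjugates of the given transvection by
the $\gamma_j$ are transvections along these lines. By
Lemma~\ref{lem:crit}, $\Gamma$ has finite index.

\section{Higher rank}
\label{sec:higher}

We now treat the remaining cases of Theorem~\ref{thm:red}. If $m = a_g$,
the result follows from Fact~\ref{fact:dom}, so we assume that $m < a_g$.

\subsection{Given unipotent element}

Let $\gamma = 1 + N$ be as in Theorem~\ref{thm:red}(a), with $h \ge 2$.
Again $\Gamma$ is infinite and hence Zariski dense. Since
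$N = \log \gamma$ lies in $\fsp(V)$ and $N^2 = 0$, the image $W$ of $N$ is
isotropic and the kernel of $N$ is $W^\perp$. From $d_h \le m < a_g$ we get
$h \le g - 1$.

Choose a rational $P \in \mathcal U_W$. As $W \subset P$ and
$P^\perp \subset W^\perp$, the element $\gamma$ preserves $P$ and acts
trivially on $P^\perp$. Thus the group
\begin{equation*}
  K = \Gamma \cap \Sp(P)
\end{equation*}
is infinite. It is normalized by $\Gamma_P$, so it is a normal subgroup of
$\Lambda_P$.

By Proposition~\ref{prop:rat}, $\Lambda_P$ is a lattice in the almost
simple Lie group $\Sp(P_\RR)$ of real rank $h \ge 2$. The theorem of
Margulis \cite[Chapter~IV]{Ma91} says that a normal subgroup of such a
lattice is finite or has finite index. Hence $K$ is an arithmetic subgroup
of $\Sp(P)$, and $\Gamma$ contains a transvection along every line of $P$.
Since $P$ contains an isotropic plane, Lemma~\ref{lem:crit} completes the
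proof of Theorem~\ref{thm:red}(a).

\subsection{General case}

For part (b), we have to find a unipotent element whose rank is small
compared to the number of moduli. It will come from a degeneration. Let
\begin{equation*}
  A_g^* = A_g \sqcup A_{g-1} \sqcup \dots \sqcup A_0
\end{equation*}
be the Satake compactification. It is a projective variety, in which
$A_k^*$ is a closed subvariety of dimension $a_k$.

\begin{fact}
  \label{fact:deg}
  Let $C \to A_g(3)$ be a morphism from a nonsingular curve, and let $p$ be
  a point of the nonsingular completion of $C$. The monodromy around $p$ is
  of the form $1 + N$ with $N^2 = 0$. If $N$ has rank $h$, the limit at $p$
  of the map $C \to A_g^*$ lies in $A_{g-h}$.
\end{fact}
\begin{proof}
  Because of the level structure, the family has semi-abelian reduction at
  $p$. The rank of $N$ is the toric rank of the limit, and the limit point
  in $A_g^*$ is its abelian part. See \cite[Expos\'e~IX]{SGA7} and
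  \cite[Theorem~V.2.3]{FaCh90}.
\end{proof}

\begin{lemma}
  \label{lem:unip}
  If $g(g+3)/4 \le m < a_g$, then $\Gamma$ contains an element $1 + N$ with
  $N^2 = 0$ such that the rank $h$ of $N$ satisfies $h \ge 1$ and
  $d_h \le m$.
\end{lemma}
\begin{proof}
  Let $c = a_g - m \ge 1$ be the codimension of $S$. The lower bound on $m$
  is equivalent to $m - c \ge g$. Define the integer $s$, with
  $1 \le s \le g$, by
  \begin{equation*}
    a_{s-1} < c \le a_s.
  \end{equation*}

  Fix a projective embedding of $A_g^*$ and a Hodge generic point $x \in S$.
  The image of $x$ does not lie in $A_{s-1}^*$. So the intersection $R$ of
  $a_{s-1} + 1$ general hyperplanes through this image is disjoint from
  $A_{s-1}^*$. Take an irreducible component through $x$ of the preimage of
  $R$ in $S$, and let $S'$ be its nonsingular locus. The component contains
  a Hodge generic point, so $S'$ is Hodge generic. Furthermore,
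  \begin{equation*}
    \dim S' \ge m - a_{s-1} - 1 \ge m - c \ge g.
  \end{equation*}

  We may therefore apply Section~\ref{sec:split} to $S'$ and an arbitrary
  line $W$. By Proposition~\ref{prop:rat}, there are a plane $P$ and a
  nonsingular curve $C \to M_P \times M_{P^\perp}$ which maps into $S'$ and
  dominates the modular curve $M_P$. Some point $p$ of the completion of $C$
  maps to a cusp of $M_P$. The monodromy around $p$ is nontrivial on $P$.
  By Fact~\ref{fact:deg}, it gives an element $1 + N \in \Gamma$ with
  $N^2 = 0$ and $N$ of some rank $h \ge 1$.

  The limit at $p$ lies in $A_{g-h} \cap R$. Since $R$ avoids $A_{s-1}^*$,
  we have $g - h \ge s$, and so
  \begin{equation*}
    d_h = a_g - a_{g-h} \le a_g - a_s \le a_g - c = m. \qedhere
  \end{equation*}
\end{proof}

By Lemma~\ref{lem:unip}, part (b) of Theorem~\ref{thm:red} follows from
part (a). Together with Lemma~\ref{lem:generic}, this proves
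Theorem~\ref{thm:main}.

\end{document}
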